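\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\calclayout
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}
\def\dd{\,\mathrm{d}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\supp{\operatorname{supp}}

\begin{document}
\title[The localized phase of the Anderson model on trees]{Sharp decay of eigenfunction correlations and discontinuity of the Anderson transition on regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

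\begin{abstract}
We study the Anderson model on the $(K+1)$-regular tree, $K\ge1$, with a potential that has a bounded density and some positive moment. At every localized energy with positive density of states, we prove that the average of $|\psi(x)|^2|\psi(y)|^2$ over eigenfunctions is asymptotic to $Cn^{-3/2}\lambda^n$, where $n$ is the distance from $x$ to $y$. We deduce that, wherever the density of states stays positive, the inverse participation ratio is bounded away from zero up to the mobility edge, and the edge itself is a localized energy. This confirms predictions of Gogolin, of Zirnbauer, and of Mirlin and Fyodorov. On $\mathbb Z$ we also identify the rate of dynamical localization in expectation and show that it is strictly smaller than the minimal Lyapunov exponent.
\end{abstract}
\subjclass[2020]{Primary: 82B44; Secondary: 47B80, 60B20, 60J80}
\keywords{Anderson model, Bethe lattice, mobility edge, inverse participation ratio, Feynman--Kac representation, conditioned limit theorem}
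\maketitle

\section{Introduction}

\subsection{Background and motivation}

Fix an integer $K\ge1$ and let $\T$ be the tree in which every vertex has $K+1$ neighbours. Thus $\T=\mathbb Z$ if $K=1$, and $\T$ is the Bethe lattice if $K\ge2$. Choose a root $o$ and a ray $o=x_0,x_1,x_2,\dots$. The Anderson model is the random self-adjoint operator
\[
(H\psi)(x)=\sum_{y\sim x}\psi(y)+V_x\psi(x)
\]
on $\ell^2(\T)$. Our standing assumption is the following. It covers uniform, Gaussian and Cauchy disorder of any strength.

\medskip
{\bf (H1)} The $V_x$ are i.i.d.\ with a bounded density $\rho$, and $\E|V_o|^\kappa<\infty$ for some $\kappa\in(0,1)$.
\medskip

Almost surely all eigenvalues $E_k$ of $H$ are simple \cite{JL}. Let $\psi_k$ be the normalized eigenfunctions. For $a,b\ge1$, $n\ge0$ and Borel sets $I\subset\R$, put
\[
M_n^{a,b}(I):=\E\sum_{k:\,E_k\in I}|\psi_k(o)|^a|\psi_k(x_n)|^b .
\]
The measure $M_n^{1,1}$ is the averaged eigenfunction correlator. By Wiener's theorem, $M_n^{2,2}$ is the long-time transition probability:
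\begin{equation}\label{wiener}
M_n^{2,2}(I)=\lim_{T\to\infty}\frac1T\int_0^T\E\big|\langle\delta_{x_n},e^{-itH}1_I(H)\delta_o\rangle\big|^2\dd t .
\end{equation}
The density of $M_0^{2,2}$ with respect to $M_0^{1,1}$ is the inverse participation ratio, that is, the mean of $\sum_x|\psi(x)|^4$ over the eigenfunctions of a given energy.

The physics literature makes two precise predictions about these quantities. The first is that $M_n^{2,2}$, at a fixed energy, decays like $n^{-3/2}$ times an exponential. For weak disorder on the line this goes back to Gogolin, Mel'nikov and Rashba \cite{GMR,Gog}. On the Bethe lattice it was derived by Zirnbauer \cite{Zir} for the supersymmetric sigma model and by Mirlin and Fyodorov \cite{MF} for the Anderson model. The second prediction comes from the same works on the Bethe lattice; see also \cite{TM,RT}. It says that the inverse participation ratio does not tend to zero at the mobility edge, but jumps. On $\mathbb Z^d$, $d\ge3$, it is instead expected to vanish continuously.

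The rigorous results that we know concern exponential orders. For $K=1$, Kunz and Souillard \cite{KS} proved exponential decay of $M_n^{1,1}$, and Ge and Zhao \cite{GZ} proved exponential dynamical localization in expectation for singular potentials. Rifkind and Vir\'ag \cite{RV} found the shape of the eigenfunctions in a weak disorder scaling limit. Jitomirskaya, Kr\"uger and Liu \cite{JKL} showed, for the almost Mathieu operator, that the decay rate in expectation exists and equals the Lyapunov exponent.

For $K\ge2$, Abou-Chacra, Anderson and Thouless \cite{AAT} proposed a linear eigenvalue criterion for the transition. Localization at large disorder and at extreme energies was proved by Aizenman and Molchanov \cite{AM}. Aizenman and Warzel \cite{AW} showed that the moments of order $s<1$ of the Green function are exponential up to constant factors. They derived criteria for localization and delocalization which leave out the critical case. Bapst \cite{Bap} located the transition as $K\to\infty$, and Aggarwal and Lopatto \cite{AL} proved that mobility edges exist for large $K$. To our knowledge, neither prediction has been proved for the Anderson model at fixed disorder.

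In this paper we prove both. The approach comes from the work of Ren, Song and Zhu \cite{RSZ} on subcritical branching killed L\'evy processes. They write a survival probability as an expectation over one path, with all branching effects collected in a Feynman--Kac weight. After an Esscher transform at the minimum of the Laplace exponent the path is centred, and a conditioned limit theorem gives a factor $t^{-3/2}$. We show that eigenfunction correlations have the same structure. The logarithm of the eigenfunction along a geodesic replaces the L\'evy process, and the normalization $\|\psi\|=1$ replaces the killing barrier.

\subsection{Main results}

We need some notation. For $y\ne o$, let $\T_y$ consist of $y$ and its descendants, let $H_y$ be the restriction of $H$ to $\ell^2(\T_y)$, and let $\mu_y$ be the spectral measure of $H_y$ at $\delta_y$. For $E\in\R$ set
\[
Z_y=Z_y(E):=\int\frac{\mu_y(\mathrm dt)}{(E-t)^2},\qquad
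G_y=G_y(E):=\int\frac{\mu_y(\mathrm dt)}{E-t}\quad\text{if }Z_y<\infty .
\]
Following Simon and Wolff \cite{SW}, we define the set of \emph{localized energies} by
\[
\cL:=\{E\in\R:\ Z_y(E)<\infty\text{ almost surely}\}.
\]
For $E\in\cL$, define $\phi$ on $\T$ by $\phi(o)=1$ and $\phi(y)=G_y\phi(x)$ when $y$ is a child of $x$. Then $\|\phi\|^2=1+\sum_{y\sim o}Z_y$. By Lemma \ref{lem-average} below, $M_n^{a,b}$ is carried by $\cL$ and has the density
\begin{equation}\label{def-m}
m_n^{a,b}(E):=\E\Big[\rho\Big(E-\sum_{y\sim o}G_y\Big)\,|\phi(x_n)|^b\,\|\phi\|^{2-a-b}\Big],\qquad E\in\cL .
\end{equation}
We always use this version. The density of states is $\nu:=m_0^{1,1}$. Put
\[
\cL_+:=\{E\in\cL:\nu(E)>0\},\qquad
\cL_\eta:=\{E\in\cL:\ |E|\le1/\eta,\ \nu(E)\ge\eta\},\quad\eta>0 .
\]
Almost surely, every eigenvalue of $H$ lies in $\cL_+$. On this set the inverse participation ratio is $\mathcal I(E):=m_0^{2,2}(E)/\nu(E)$.

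Let $(G_i,Z_i)$, $i\ge1$, be independent copies of $(G_y,Z_y)$, and let $V$ be an independent copy of $V_o$. Set
\begin{equation}\label{def-W}
W:=E-V-\sum_{i=1}^{K-1}G_i,\qquad Y:=1+\sum_{i=1}^{K-1}Z_i .
\end{equation}
Let $\rho_W$ be the density of $W$, and let $\lambda(E)$ be the spectral radius on $L^2(\R)$ of the operator
\begin{equation}\label{def-lambda}
g\longmapsto\int_\R\rho_W(\,\cdot\,+w)\,g(1/w)\,\frac{\mathrm dw}{|w|}.
\end{equation}
For $K=1$ this is the operator of \cite{KS}. For $K\ge2$ it is a form of the operator of \cite{AAT}.

The first theorem gives the decay of the correlations in the whole localized phase.

\begin{theorem}\label{thm-decay}
Assume {\bf (H1)} and let $E\in\cL_+$. Then $0<\lambda(E)<1$ and $K\lambda(E)\le1$. Moreover, there are constants $C_a(E)$, $C'_a(E)$ and $C''(E)$ in $(0,\infty)$ such that the following hold as $n\to\infty$.
\begin{enumerate}
\item If $a,b>1$, then
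\[
m_n^{a,b}(E)=\frac{C_a(E)C_b(E)}{\Gamma\big(\frac{a+b}2-1\big)}\,n^{-3/2}\lambda(E)^n\big(1+O(n^{-1})\big).
\]
\item If $a>1$, then
\[
m_n^{a,1}(E)=m_n^{1,a}(E)=C'_a(E)\,n^{-1/2}\lambda(E)^n\big(1+O(n^{-1})\big).
\]
\item $m_n^{1,1}(E)=C''(E)\,\lambda(E)^n\big(1+O(n^{-1})\big)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) with $a=b=2$ is the first prediction. No large disorder or fractional moment condition is assumed, and the critical value $K\lambda(E)=1$ is allowed. Part (3) needs only the Perron--Frobenius theory of \eqref{def-lambda} and is included for comparison. The same three powers of $n$ occur in \cite[Theorem 1.1]{RSZ}.
\end{remark}

The second theorem shows that the transition is discontinuous.

\begin{theorem}\label{thm-jump}
Assume {\bf (H1)}. For every $\eta>0$, the set $\cL_\eta$ is compact and
\[
\inf_{E\in\cL_\eta}\mathcal I(E)>0 .
\]
If $\rho$ is bounded away from zero on compact sets, then $\cL=\cL_+$, this set is closed, and $\mathcal I$ is bounded away from zero on its bounded subsets.
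\end{theorem}

\begin{remark}
Consider a mobility edge that is a limit of localized energies along which $\nu$ stays bounded away from zero. For Gaussian or Cauchy disorder the condition on $\nu$ is automatic. Then the edge belongs to $\cL_+$, so Theorem \ref{thm-decay} holds there. The density of the return probability $M_0^{2,2}$ is bounded below along these energies, while it vanishes outside $\cL$. This is the second prediction. We do not determine the value of $\lambda$ at the edge, and we do not study the delocalized side.
\end{remark}

For $K=1$ we can integrate over the energy. In this case the spectrum is almost surely $S:=\supp\rho+[-2,2]$, and we shall see that $\cL_+=\supp\rho+(-2,2)$. Let $\Lambda(E)$ be the Lyapunov exponent.

\begin{theorem}\label{thm-line}
Assume {\bf (H1)} and let $K=1$.
\begin{enumerate}
\item If $I\subset\cL_+$ is compact, then $C_2$ is bounded away from $0$ and $\infty$ on $I$, and
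\[
M_n^{2,2}(I)=\big(1+O(n^{-1})\big)\,n^{-3/2}\int_IC_2(E)^2\lambda(E)^n\dd E .
\]
\item Let $I$ be an open interval that meets $S$, possibly $I=\R$, and put $\gamma_I:=-\log\sup_{I\cap S}\lambda$. Then
\[
\lim_{n\to\infty}\frac1n\log\E\sup_{t\in\R}\big|\langle\delta_n,e^{-itH}1_I(H)\delta_0\rangle\big|
=\lim_{n\to\infty}\frac1n\log M_n^{1,1}(I)=-\gamma_I,
\]
and $0<\gamma_I<\inf_{I\cap S}\Lambda$.
\end{enumerate}
\end{theorem}

So the decay rate in expectation studied in \cite{JKL} exists for the Anderson model too, but here it differs from the minimal Lyapunov exponent.

\subsection{Proof strategies and organization of the paper}

Section \ref{sec-prelim} contains the spectral averaging formula and the facts we need on transfer operators. Section \ref{sec-conditioned} proves a conditioned limit theorem for killed products of transfer matrices. Theorem \ref{thm-decay} is proved in Section \ref{sec-decay}, and Theorems \ref{thm-jump} and \ref{thm-line} in Section \ref{sec-rest}.

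The main steps are as follows. Writing the negative power of $\|\phi\|$ in \eqref{def-m} as a Gaussian integral gives a Feynman--Kac formula for a Markov chain on $\R^2$ (Lemma \ref{lem-FK}). It is a probabilistic counterpart of the supersymmetric transfer formulas in \cite{MF}. A reflection symmetry shows that the natural tilt of this chain is the one at the minimum of its Laplace exponent.

The conditioned limit theorem of \cite{RSZ} needs independent increments, and the theorems for matrix products in \cite{GLP} treat a hard barrier without tilting. We therefore prove our own, by continuing a resolvent through its branch point. For this we use a far-field/core decomposition, a device from the stability theory of pulled fronts \cite{AS}. Finally, Theorem \ref{thm-jump} follows from a truncated first moment bound. That bound stays finite at criticality because $\sum n^{-3/2}<\infty$.

We write $\langle z\rangle=(1+z^2)^{1/2}$. The letter $C$ without indices denotes finite constants that may change from line to line.

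\section{Preliminaries}\label{sec-prelim}

\subsection{Spectral averaging}

For $\Im\zeta>0$, put $\phi_y=(\zeta-H_y)^{-1}\delta_y$, $G_y(\zeta)=\phi_y(y)$ and $Z_y(\zeta)=\|\phi_y\|^2$. By the resolvent identity, $\phi_y=G_y\phi_{y'}$ on $\T_{y'}$ for each of the $K$ children $y'$ of $y$, and
\begin{equation}\label{recursion}
G_y=\Big(\zeta-V_y-\sum_{y'}G_{y'}\Big)^{-1},\qquad Z_y=|G_y|^2\Big(1+\sum_{y'}Z_{y'}\Big).
\end{equation}
As $\tau\downarrow0$, $Z_y(E+i\tau)$ increases to $Z_y(E)$. If the limit is finite, then $\phi_y$ converges in norm. Hence, for $E\in\cL$, \eqref{recursion} holds almost surely at $\zeta=E$, the function $\phi$ has no zeros, and $H\phi=E\phi$ at every vertex other than $o$.

In addition to \eqref{def-W}, define
\[
\Sigma_0:=\sum_{i=1}^KG_i,\qquad Y_0:=1+\sum_{i=1}^KZ_i,\qquad W_0:=E-V-\Sigma_0 .
\]
The density of $W_0$ is $\rho_0(z):=\E\rho(E-\Sigma_0-z)$. Both $\rho_0$ and $\rho_W$ are bounded by $\|\rho\|_\infty$. By \eqref{recursion}, $1/G_y$ has the law of $W_0$. Therefore
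\begin{equation}\label{G-tail}
\P(|G_y|>t)\le2\|\rho\|_\infty/t,\qquad \nu(E)=\E\rho_0(G_y)=\int_\R\rho_0(w)\rho_0(1/w)\dd w .
\end{equation}
In particular, $\E|W|^\kappa$ and $\E|W_0|^\kappa$ are bounded on bounded subsets of $\cL$.

\begin{lemma}\label{lem-average}
We have $M_n^{a,b}(\mathrm dE)=1_\cL(E)\,m_n^{a,b}(E)\dd E$. If $K=1$, then $\cL=\R$.
\end{lemma}

\begin{proof}
Let $K=1$. By the theorems of Furstenberg \cite{Fur} and Oseledets, the eigenvalue equation at the sites $1,2,\dots$ almost surely has a nonzero, exponentially decaying solution $u$. The direction of $(u(1),u(2))$ is independent of $V_1$, so $u(0)=(E-V_1)u(1)-u(2)\ne0$ almost surely. Thus $\delta_1$ lies in the range of $E-H_1$, and $E\in\cL$.

Let $K\ge2$. For a.e.\ $E$, the boundary value $G_y(E+i0)$ is almost surely finite and nonzero. By \eqref{recursion}, $p=\P(Z_y(E)<\infty)$ then satisfies $p=p^K$. So for every $K$ we have $\P(Z_y(E)<\infty)=1_\cL(E)$ for a.e.\ $E$.

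Now fix $(V_x)_{x\ne o}$. Let $B$ be the set of $E$ such that $Z_y(E)<\infty$ for all $y\sim o$, and put $v(E)=E-\sum_{y\sim o}G_y(E)$ on $B$. Let $\mu^v$ be the spectral measure of $H$ at $\delta_o$ when $V_o=v$. We use two facts on rank one perturbations \cite{SW}, \cite[Chapter 5]{AWbook}. First, $\int\mu^v\dd v$ is Lebesgue measure. Second, the pure point part of $\mu^v$ is its restriction to $B$, and it is carried by $\{E\in B:v(E)=v\}$. At such an energy the normalized eigenfunction is $\phi/\|\phi\|$, and $\mu^v(\{E\})=\|\phi\|^{-2}$. Hence
\[
\int\rho(v)\sum_{E_k\in I}|\psi_k(o)|^a|\psi_k(x_n)|^b\dd v
=\int_{I\cap B}\rho(v(E))\,|\phi(x_n)|^b\|\phi\|^{2-a-b}\dd E .
\]
Taking expectations completes the proof.
\end{proof}

\begin{lemma}\label{lem-elliptic}
For every $\eta>0$ we have $\inf_{E\in\cL_\eta}\P(|W|<2)>0$.
\end{lemma}

\begin{proof}
Put $z_j=1/G_{x_j}$. By \eqref{recursion}, $z_{j+1}=1/(W_j-z_j)$, where $W_1,\dots,W_m$ are copies of $W$ that are independent of $z_{m+1}$. If $|w|\ge2$, the map $z\mapsto1/(w-z)$ sends a subinterval of $[-1,1]$ of length $\ell$ to a subinterval of $[-1,1]$ of length at most $\ell/(1+\ell)$. So if $|z_1|\le1$ and $|W_j|\ge2$ for all $j\le m$, then $z_{m+1}$ lies in an interval of length at most $1/m$ determined by $W_1,\dots,W_m$. Thus
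\[
p_0:=\P(|W_0|\le1)\le m\,\P(|W|<2)+\|\rho\|_\infty/m .
\]
Splitting the integral in \eqref{G-tail} at $|w|=1$ and $|w|=T$ gives
\[
\nu(E)\le\|\rho\|_\infty\big((1+T^2)p_0+\P(|W_0|>T)\big).
\]
Taking $T$ large shows that $p_0$ is bounded below on $\cL_\eta$. Then take $m$ large.
\end{proof}

\subsection{Transfer operators}

In this subsection $W$ is any random variable with a bounded density $\rho_W$ and with $\E|W|^{\kappa_0}<\infty$ for some $\kappa_0\in(0,1)$. For $\xi=(\xi_1,\xi_2)\in\R^2$, define
\[
A(w)\xi=(\xi_2,\,w\xi_2-\xi_1),\qquad J\xi=(\xi_2,\xi_1),\qquad A=A(W),\qquad\cP f(\xi)=\E f(A\xi).
\]
Then $A\in SL_2(\R)$, $A^{-1}=JAJ$ and $\|A^{-1}\|=\|A\|\le1+|W|$.

\begin{lemma}\label{lem-rigid}
Let $\Theta$ be a measurable function on $\R^2$ that is not a.e.\ zero.
\begin{enumerate}
\item Suppose that almost surely $\Theta\circ A=c\,\Theta$ a.e., where $c$ is a constant with $|c|=1$. Then $c=1$ and $\Theta$ is a.e.\ constant.
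\item Suppose that $\P(|W|<2)>0$ and that almost surely $\Theta\circ A=0$ a.e.\ on $\{\Theta=0\}$. Then $\Theta\ne0$ a.e.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
A(w')A(w)^{-1}=\begin{pmatrix}1&0\\w'-w&1\end{pmatrix},\qquad
A(w)^{-1}A(w')=\begin{pmatrix}1&w-w'\\0&1\end{pmatrix}.
\]
The difference set of a set of positive measure contains a neighbourhood of $0$. So the matrices $A(w)$, with $w$ in any set of positive measure, generate the group $SL_2(\R)$. Note also that $B\mapsto\Theta\circ B$ is continuous for local convergence in measure.

(1) The matrices $B$ with $\Theta\circ B=c(B)\Theta$ a.e.\ for some $|c(B)|=1$ form a group, which must be $SL_2(\R)$. This group equals its commutator subgroup, so the homomorphism $c(\cdot)$ is trivial. It acts transitively on $\R^2\setminus\{0\}$, so $\Theta$ is a.e.\ constant.

(2) Let $\Theta'=1_{\{\Theta\ne0\}}$. The matrices $B$ with $\Theta'\circ B\le\Theta'$ a.e.\ form a closed semigroup. For $|w|<2$ the matrix $A(w)$ is conjugate to a rotation, so $A(w)^{-1}$ is a limit of positive powers of $A(w)$. Hence the semigroup is $SL_2(\R)$, and $\Theta'$ is a.e.\ constant.
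\end{proof}

Let $\cB$ be the $L^2$ space of even functions on the unit circle, with arc length on a half circle as the measure. We equip it with the symmetric bilinear form $(g,f)=\int g(J\theta)f(\theta)\dd\theta$. For $g\in\cB$, let $g^{[s]}(\xi)=|\xi|^{-s}g(\xi/|\xi|)$, and define $\cP_s$ by
\[
\cP g^{[s]}=(\cP_sg)^{[s]} .
\]
The map $\theta\mapsto A\theta/|A\theta|$ has Jacobian $|A\theta|^{-2}$. So for fixed $A$, the operator $g\mapsto g^{[s]}\circ A$ on $\cB$ has norm at most $\|A\|^{|\Re s-1|}$, and it is unitary if $\Re s=1$. Hence $\cP_s$ is bounded and holomorphic in the strip $|\Re s-1|<\kappa_0$. The same change of variables, together with $A^{-1}=JAJ$, gives
\begin{equation}\label{duality}
(g,\cP_sf)=(\cP_{2-s}g,f).
\end{equation}

For $\Re s=1$, the map $g\mapsto g^{[s]}(\cdot,1)$ is unitary from $\cB$ onto $L^2(\R)$. It transforms $\cP_s$ into $\cC U_s$, where
\begin{equation}\label{CU}
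U_sg(w)=|w|^{-s}g(1/w),\qquad \cC g(z)=\int\rho_W(z+w)g(w)\dd w .
\end{equation}
Here $U_s$ is unitary and $\|\cC\|\le1$. For $s=1$ we obtain the operator \eqref{def-lambda}. Let $\lambda$ be the spectral radius of $\cP_1$. The first part of the next lemma follows arguments of \cite{KS} and \cite{Fur}.

\begin{lemma}\label{lem-transfer}
\begin{enumerate}
\item For $\Re s=1$, the operator $\cP_s^2$ is compact, and $\|\cP_s^2\|\to0$ as $|\Im s|\to\infty$. Moreover, $0<\lambda<1$.
\end{enumerate}
Assume in addition that $\P(|W|<2)>0$.
\begin{enumerate}\setcounter{enumi}{1}
\item $\lambda$ is an algebraically simple eigenvalue of $\cP_1$, with an eigenfunction $h>0$ a.e. If $\Re s=1$, $|\zeta|\ge\lambda$ and $(s,\zeta)\ne(1,\lambda)$, then $\zeta-\cP_s$ is invertible.
\item There are $r>0$ and $\varrho<1$ such that, for $|s-1|\le r$ and $n\ge1$,
\[
\cP_s^n=\lambda_s^n\Pi_s+N_s^n,\qquad\|N_s^n\|\le C(\varrho\lambda)^n .
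\]
Here $\lambda_s$ and the rank one spectral projection $\Pi_s$ are holomorphic, $\lambda_1=\lambda$, and $\Pi_1g=(h,g)h/(h,h)$. We have $\lambda_1'=0$ and $\lambda_1''>0$. In this disc, $\lambda_s=\lambda_\sigma$ if and only if $s\in\{\sigma,2-\sigma\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a Borel set $B\subset\R$, the operators $\cC1_B$ and $1_B\cC$ have Hilbert--Schmidt norm $\|\rho_W\|_2|B|^{1/2}$. Since $1_{\{|w|>T\}}U_s=U_s1_{\{|w|<1/T\}}$, the operator $\cC U_s\cC$ is within $CT^{-1/2}$ in norm of $(\cC1_B)U_s(1_B\cC)$, where $B=\{1/T\le|w|\le T\}$. The outer factors are compact. By the Riemann--Lebesgue lemma, $U_s\to0$ weakly as $|\Im s|\to\infty$. This proves the first two claims.

Since $\cP_11\ge\E\|A\|^{-1}$, we have $\lambda>0$. By the Krein--Rutman theorem there is a nonzero $h\ge0$ with $\cP_1h=\lambda h$. As $\cP_1$ is an average of unitaries, $\lambda\le1$. Equality would force $h^{[1]}\circ A=h^{[1]}$ almost surely. This contradicts Lemma \ref{lem-rigid}(1), because $h^{[1]}$ is homogeneous of degree $-1$.

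(2) Lemma \ref{lem-rigid}(2) gives $h>0$ a.e. By (1), every nonzero spectral value of $\cP_s$ is an eigenvalue. Let $\cP_sg=\zeta g$ with $g\ne0$ and $\zeta\ne0$. Write $g^{[s]}=|g^{[s]}|\Theta$ with $|\Theta|=1$, and put $c=\zeta/|\zeta|$. On the unit circle,
\[
\cP_1|g|(\theta)-|\zeta||g(\theta)|=\tfrac12\E\big[|g^{[s]}(A\theta)|\,|\Theta(A\theta)-c\,\Theta(\theta)|^2\big]=:\Delta(\theta).
\]
Pairing with $h$ and using \eqref{duality}, we get
\begin{equation}\label{defect}
(\lambda-|\zeta|)\,(h,|g|)=(h,\Delta)\ge0 .
\end{equation}
Suppose that $|\zeta|\ge\lambda$. Then $|\zeta|=\lambda$ and $\Delta=0$. Hence $\cP_1|g|=\lambda|g|$, so $|g|>0$ a.e.\ and $\Theta\circ A=c\,\Theta$. By Lemma \ref{lem-rigid}(1), $c=1$ and $\Theta$ is constant. Thus $\zeta=\lambda$, $s=1$ and $(h,g)\ne0$. The last property shows that the eigenspace is one-dimensional. There is no Jordan block, because $(h,(\lambda-\cP_1)f)=0\ne(h,h)$ for all $f$.

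(3) The decomposition follows from (2) and analytic perturbation theory \cite[Chapter VII]{Kato}. By \eqref{duality}, $\lambda_s=\lambda_{2-s}$. So $\lambda'_1=0$, and $\lambda_{1+i\tau}$ is real and positive for small real $\tau$. Put
\begin{equation}\label{def-hs}
h_s:=(\Pi_sh)^{[s]},\qquad \dot h:=\partial_sh_s|_{s=1},\qquad\ell:=\dot h/h_1 .
\end{equation}
The function $\ell$ is real, and $\ell(t\xi)=\ell(\xi)-\log t$ for $t>0$. Apply \eqref{defect} with $s=1+i\tau$ and $g=\Pi_sh$, for which $c=1$. Along a sequence $\tau\to0$ we have $(h_s-h_1)/\tau\to i\dot h$ a.e., and hence $(\Theta-1)/\tau\to i\ell$ a.e. Dividing by $\tau^2$ and using Fatou's lemma gives
\[
\lambda_1''\,(h,h)\ge\int h(J\theta)\,\E\big[h_1(A\theta)(\ell(A\theta)-\ell(\theta))^2\big]\dd\theta .
\]
The right side is positive by Lemma \ref{lem-rigid}(1), since $\ell$ is not constant. Thus, for small $r$, $\lambda_s$ is an injective function of $(s-1)^2$. This gives the last claim.
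\end{proof}

The function $\log\lambda_s$ plays the role of the Laplace exponent in \cite{RSZ}, and $s=1$ is its minimum.

\section{Conditioned limit theorems for products of transfer matrices}\label{sec-conditioned}

In this section $(W,Y)$ is any random pair that satisfies the following condition.

\medskip
{\bf (H2)} $Y\ge1$, $W$ has a bounded density, $\P(|W|<2)>0$, and $\E(|W|+Y)^{\kappa_0}<\infty$ for some $\kappa_0\in(0,1)$.
\medskip

Define the Feynman--Kac operator $\cQ$ and a symmetric bilinear form by
\[
\cQ f(\xi):=\E\big[e^{-Y\xi_2^2}f(A\xi)\big],\qquad[g,f]:=\int_{\R^2}g(J\xi)f(\xi)\dd\xi .
\]
The substitution $\xi_1\mapsto W\xi_2-\xi_1$ shows that $[g,\cQ f]=[\cQ g,f]$. Put $\omega(\xi)=\max(|\xi|,|\xi|^{-1})$ and $\chi=1_{\{|\xi|\le1\}}$. Let $\cX_\beta$ be the space of even functions on $\R^2$ with
\[
\|f\|_{\beta}:=\|\omega^\beta f\|_{L^2(\R^2)}<\infty .
\]
Note that $|[g,f]|\le\|g\|_\beta\|f\|_{-\beta}$.

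\begin{theorem}\label{thm-conditioned}
Assume {\bf (H2)}. There are a constant $c_0>0$ and an a.e.\ positive function $R\in\bigcap_{\eps>0}\cX_{-\eps}$ with $\cQ R=\lambda R$ such that the following hold for every $\eps>0$.
\begin{enumerate}
\item For all $f,g\in\cX_\eps$ and $n\ge1$,
\[
\big|n^{3/2}\lambda^{-n}[g,\cQ^nf]-[R,g][R,f]\big|\le Cn^{-1}\|f\|_\eps\|g\|_\eps .
\]
\item For all $g\in\cX_\eps$ and $F\in\cB$,
\[
n^{1/2}\lambda^{-n}[g,\cQ^n(\chi F^{[1]})]=c_0\,(h,F)\,[R,g]+O(n^{-1}).
\]
\item Let $Y\equiv1$, and let $\rho_W$ range over a compact subset of $L^1(\langle w\rangle^{\kappa_0}\mathrm dw)$ whose elements satisfy {\bf (H2)}. Then the constant in (1) can be chosen uniformly, and $R\in\cX_{-\eps}$ depends continuously on $\rho_W$.
\end{enumerate}
\end{theorem}

The norms increase with $\eps$, and (1) determines $R$. So it suffices to treat small $\eps$. We first make some preparations.

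The Mellin transform $\hat f(s)(\theta)=\int_0^\infty f(t\theta)t^{s-1}\dd t$ takes values in $\cB$. It satisfies
\begin{equation}\label{mellin}
\int_\R\|\hat f(1-\beta+i\tau)\|_\cB^2\dd\tau=\pi\big\||\xi|^{-\beta}f\big\|_{L^2}^2,\qquad
\widehat{\cP f}(s)=\cP_s\hat f(s).
\end{equation}
For $f\in\cX_\eps$ it is holomorphic in $|\Re s-1|<\eps$. Lemma \ref{lem-transfer}(1),(2) and the identity $(\zeta-\cP_s)^{-1}=(\zeta+\cP_s)(\zeta^2-\cP_s^2)^{-1}$, used for large $|\Im s|$, give
\begin{equation}\label{free-circle}
\sup_{\Re s=1}\|(\zeta-\cP_s)^{-1}\|<\infty\qquad\text{if }|\zeta|\ge\lambda,\ \zeta\ne\lambda .
\end{equation}
For $\zeta=\lambda$, the same bound holds on the part of the line where $|\Im s|\ge r/2$. By Cauchy's estimates, $\cP_s$ is uniformly Lipschitz near the line. Combining this with Lemma \ref{lem-transfer}(3), we see that every sufficiently small $\eps<\min(r/2,\kappa_0/4)$ has the following property. We fix such an $\eps$.

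\medskip
{\bf (P)} For real $\sigma\le1$ close to $1$, the function $s\mapsto(\lambda_\sigma-\cP_s)^{-1}$ is holomorphic on the strip $1-\eps\le\Re s\le1$ except at $s=\sigma$, and it is bounded there outside any neighbourhood of $\sigma$. If $\sigma<1$, the singularity is a simple pole whose residue is a multiple of $\Pi_\sigma$.
\medskip

\begin{lemma}\label{lem-weights}
The operators $\cP$ and $\cQ$ are bounded on $\cX_\beta$ for $|\beta|\le\eps$. The operators
\[
D:=\cQ\chi-\chi\cP,\qquad D_1:=\chi\cQ-\cP\chi,\qquad\cP\chi-\chi\cP,\qquad(1-\chi)\cQ^2
\]
are bounded from $\cX_{-\eps}$ to $\cX_\eps$. The operator $\omega^{-\eps}\cQ^2$ is compact on $\cX_0$.
\end{lemma}

\begin{proof}
Let $B\in SL_2(\R)$ be random, and let $k$ be a random function with $|k|\le N\omega^{-\beta'}$. The map $B$ preserves Lebesgue measure and changes $\omega$ by a factor of at most $\|B\|$. By Minkowski's inequality,
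\begin{equation}\label{mult}
\big\|\E[k\cdot f\circ B]\big\|_\beta\le\E\big[N\|B\|^{|\beta-\beta'|}\big]\,\|f\|_{\beta-\beta'} .
\end{equation}
Taking $\beta'=0$ proves the first claim. For the second, take $\beta=\eps$ and $\beta'=2\eps$. The multipliers $k$ of the first three operators are bounded by
\[
|\chi(\xi)-\chi(A\xi)|+\chi(\xi)(1-e^{-Y\xi_2^2})\le(\|A\|^{2\eps}+Y^\eps)\,\omega(\xi)^{-2\eps},
\]
because $\chi(\xi)\ne\chi(A\xi)$ implies $\omega(\xi)\le\|A\|$. Since $Y\ge1$ and $(A\xi)_1=\xi_2$, the multiplier of $(1-\chi)\cQ^2$ is at most $1_{\{|\xi|>1\}}e^{-|A\xi|^2}\le\|A\|^{2\eps}\omega(\xi)^{-2\eps}$, where $A$ is the matrix of the first step.

By \eqref{mellin}, $\cP^2$ acts on $\cX_0$ as a Fourier multiplier in the variable $\log|\xi|$. Its symbol $\cP_{1+i\tau}^2$ is compact, norm continuous in $\tau$, and vanishes at infinity. It is therefore a uniform limit of finite sums of terms $p(\tau)\Pi$, with $p\in C_c(\R)$ and $\Pi$ of rank one. Each such multiplier, followed by multiplication by $\omega^{-\eps}$, is Hilbert--Schmidt. So $\omega^{-\eps}\cP^2$ is compact. Finally, a positive operator on $L^2$ that is dominated by a compact operator is compact \cite{DF}, and $0\le\cQ\le\cP$.
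\end{proof}

Recall that operators with closed range and finite-dimensional kernel form an open set on which the index is locally constant \cite[Section IV.5]{Kato}. So if such an operator is injective and is a norm limit of invertible operators, then it is invertible.

\begin{lemma}\label{lem-fredholm}
If $|\zeta|\ge\lambda$ and $\zeta\ne\lambda$, then $\zeta-\cQ$ is invertible on $\cX_0$. On $\cX_\eps$, the operator $\lambda-\cQ$ has closed range and finite-dimensional kernel.
\end{lemma}

\begin{proof}
By \eqref{mellin} and \eqref{free-circle}, $\cP$ has spectral radius at most $\lambda$ on $\cX_0$. By domination, so does $\cQ$. This settles the case $|\zeta|>\lambda$.

Let $|\zeta|=\lambda$. Put $\beta=0$ if $\zeta\ne\lambda$, and $\beta=\eps$ if $\zeta=\lambda$. For $v\in\cX_\beta$ and $f=(\zeta-\cQ)v$, we have
\begin{equation}\label{two-identities}
(\zeta-\cP)\chi v=\chi f+D_1v,\qquad\zeta^2v=\zeta f+\cQ f+\cQ^2v .
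\end{equation}
By \eqref{free-circle} or {\bf (P)}, $(\zeta-\cP_s)^{-1}$ is bounded on the line $\Re s=1-\beta$. We bound $\chi v$ by the first identity and \eqref{mellin}, and $(1-\chi)v$ by the second identity. With Lemma \ref{lem-weights}, this gives $\|v\|_\beta\le C\|f\|_\beta+C\|v\|_{-\eps}$. Using the second identity again, we get
\[
\|v\|_\beta\le C\|(\zeta-\cQ)v\|_\beta+C\|\omega^{-\eps}\cQ^2v\|_0 .
\]
The operator in the last term is compact. Hence $\zeta-\cQ$ has closed range and finite-dimensional kernel on $\cX_\beta$.

It remains to prove injectivity on $\cX_0$. The norms $\lambda^{-n}\|\cP_{1+i\tau}^n\|$ are bounded in $n$ and $\tau$. This follows from Lemma \ref{lem-transfer}(3) for small $|\tau|$, from Lemma \ref{lem-transfer}(1) for large $|\tau|$, and from Lemma \ref{lem-transfer}(2) and compactness in between. They tend to $0$ for each $\tau\ne0$. So $\lambda^{-n}\cP^n\to0$ strongly on $\cX_0$. If $\cQ v=\zeta v$, then $|v|\le\lambda^{-n}\cP^n|v|$ for all $n$, and hence $v=0$.
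\end{proof}

To handle the point $\zeta=\lambda$, we add one function to $\cX_\eps$. For $|s-1|<\eps$, the function $h_s$ in \eqref{def-hs} is holomorphic in $s$ with values in $\cX_{-\eps}$. It satisfies $\cP h_s=\lambda_sh_s$ and $\chi h_s\notin\cX_\eps$. Define
\[
\cT(s)(v_0,\alpha):=(\lambda_s-\cQ)(v_0+\alpha\chi h_s)=(\lambda_s-\cQ)v_0-\alpha Dh_s .
\]
By Lemma \ref{lem-weights}, $\cT(s):\cX_\eps\oplus\mathbb C\to\cX_\eps$ is bounded and holomorphic in $s$.

\begin{lemma}\label{lem-invertible}
The operator $\cT(1)$ is invertible.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-fredholm}, $\cT(1)$ has closed range and finite-dimensional kernel. So the following two steps suffice.

{\bf Step 1.} We show that $\cT(\sigma)$ is invertible for real $\sigma<1$ close to $1$. Here $\lambda_\sigma>\lambda$ and $\chi h_\sigma\in\cX_0$, so injectivity follows from Lemma \ref{lem-fredholm}.

Given $f\in\cX_\eps$, let $v=(\lambda_\sigma-\cQ)^{-1}f\in\cX_0$. The identities \eqref{two-identities} hold with $\zeta=\lambda_\sigma$. They show that $(1-\chi)v$ and $g:=(\lambda_\sigma-\cP)\chi v$ belong to $\cX_\eps$. On $\Re s=1$, the Mellin transform of $\chi v-\alpha\chi h_\sigma$ equals
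\[
(\lambda_\sigma-\cP_s)^{-1}\hat g(s)-\frac{\alpha\,\Pi_\sigma h}{s-\sigma}.
\]
By {\bf (P)}, we can choose $\alpha$ so that the pole at $\sigma$ cancels. This function is then holomorphic for $1-\eps<\Re s\le1$, with bounded $L^2$ norms on vertical lines. By the Paley--Wiener theorem, $\chi v-\alpha\chi h_\sigma\in\cX_\eps$. Thus $f=\cT(\sigma)(v-\alpha\chi h_\sigma,\alpha)$.

{\bf Step 2.} We show that $\cT(1)$ is injective. Suppose that $v=v_0+\alpha\chi h_1$ satisfies $\cQ v=\lambda v$. Then $|v|=v_1+|\alpha|\chi h_1$ with $|v_1|\le|v_0|$, and $\lambda|v|\le\cQ|v|$. Hence
\[
g:=(\cP-\lambda)|v|\ge(\cP-\cQ)|v|\ge0 .
\]
Also $g=(\cP-\lambda)v_1+|\alpha|(\cP\chi-\chi\cP)h_1\in\cX_\eps$. For $1<s<1+\eps$,
\[
\Pi_s\hat g(s)=(\lambda_s-\lambda)\,\Pi_s\Big(\hat v_1(s)+\frac{|\alpha|h}{s-1}\Big).
\]
Since $\lambda_1'=0$, the right side tends to $0$ as $s\downarrow1$. So $(h,\hat g(1))=0$, and therefore $g=0$. It follows that $(\cP-\cQ)|v|=0$. As $1-e^{-Y\xi_2^2}>0$ a.e., we get $\cP|v|=0$. Thus $v=0$, that is, $v_0=0$ and $\alpha=0$.
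\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conditioned}]
For $s$ near $1$ and $f\in\cX_\eps$, write $\cT(s)^{-1}f=(v_s(f),\alpha_s(f))$, and set
\[
\cG(s)f:=v_s(f)+\alpha_s(f)\chi h_s .
\]
Then $\cG(s):\cX_\eps\to\cX_{-\eps}$ is holomorphic, and $(\lambda_s-\cQ)\cG(s)f=f$. For real $s<1$ we have $\cG(s)f\in\cX_0$, so
\begin{equation}\label{neumann}
\cG(s)f=\sum_{n\ge0}\lambda_s^{-n-1}\cQ^nf .
\end{equation}

{\bf Step 1.} We identify $\cG'(1)$. By \eqref{neumann}, it is symmetric for $[\cdot,\cdot]$. It is also positive, because $\lambda_s$ decreases as $s\uparrow1$. Differentiating at $s=1$ and using $\lambda_1'=0$, we get
\[
(\lambda-\cQ)\cG'(1)f=0,\qquad\cG'(1)f=v_1'(f)+\alpha_1'(f)\chi h_1+\alpha_1(f)\chi\dot h .
\]
If $\alpha_1(f)=0$, then $\cG'(1)f=0$ by Lemma \ref{lem-invertible}. If $\alpha_1(f)\ne0$, then $\cG'(1)f\ne0$. Indeed, $\dot h+h_1\log|\xi|$ is homogeneous of degree $-1$. So the $L^2$ norm of $\dot h$ on $\{e^{-j-1}<|\xi|<e^{-j}\}$ grows linearly in $j$, while those of the other two terms stay bounded. Since $\cT(1)(0,-1)=Dh_1$, we have
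\begin{equation}\label{Dh}
\cG(1)Dh_1=-\chi h_1,\qquad\cG'(1)Dh_1\ne0 .
\end{equation}
Hence $\cG'(1)$ has rank one. Put $\varsigma^2=\lambda_1''/\lambda$. By positivity and symmetry, there is a nonzero $R\ge0$ in $\cX_{-\eps}$ such that
\begin{equation}\label{def-R}
\frac{\lambda}{\sqrt{2\pi\varsigma^2}}\,\cG'(1)f=[R,f]\,R .
\end{equation}
We have $\cQ R=\lambda R$, so $R>0$ a.e.\ by Lemma \ref{lem-rigid}(2).

{\bf Step 2.} We prove (1). Let $\|f\|_\eps,\|g\|_\eps\le1$, and put $\Phi(z)=\sum_{n\ge0}\lambda^{-n}[g,\cQ^nf]z^n$. By Lemma \ref{lem-fredholm}, $\Phi$ is holomorphic in a neighbourhood of $\{|z|\le1\}\setminus\{1\}$. By Lemma \ref{lem-transfer}(3), there is a holomorphic function $s(k)=1-\sqrt2k/\varsigma+O(k^2)$ near $k=0$ with $1-\lambda/\lambda_{s(k)}=k^2$. By \eqref{neumann}, for real $z<1$ close to $1$,
\[
\Phi(z)=\Psi(\sqrt{1-z}),\qquad\text{where }\Psi(k):=\lambda_{s(k)}[g,\cG(s(k))f] .
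\]
The function $\Psi$ is holomorphic near $0$, and \eqref{def-R} gives $\Psi'(0)=-2\sqrt\pi\,[R,g][R,f]$. So for some $r_0>0$, $\Phi$ extends to a bounded holomorphic function on $\{|z|<1+2r_0\}\setminus[1,\infty)$. Deform the contour in Cauchy's formula to the circle $|z|=1+r_0$ and the two sides of the slit. This gives
\begin{align*}
\lambda^{-n}[g,\cQ^nf]&=\frac1{2\pi i}\int_0^{r_0}\frac{\Psi(-i\sqrt t)-\Psi(i\sqrt t)}{(1+t)^{n+1}}\dd t+O\big((1+r_0)^{-n}\big)\\
&=-\frac{\Psi'(0)}{2\sqrt\pi}\,n^{-3/2}+O(n^{-5/2}),
\end{align*}
uniformly in $f$ and $g$.

{\bf Step 3.} We prove (2). We have
\[
\cQ^n\chi=\chi\cP^n+\sum_{j=0}^{n-1}\cQ^jD\,\cP^{n-1-j}.
\]
In $\cX_{-\eps}$, $\lambda^{-m}\cP^mF^{[1]}=c_Fh_1+O(\varrho^m)$ with $c_F=(h,F)/(h,h)$. By (1) and Lemma \ref{lem-weights},
\[
\lambda^{-n}[g,\cQ^n(\chi F^{[1]})]=c_F\Big([g,\chi h_1]+\sum_{j<n}\lambda^{-j-1}[g,\cQ^jDh_1]\Big)+O(n^{-3/2}).
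\]
The series over all $j\ge0$ converges absolutely. By \eqref{neumann} and \eqref{Dh}, its sum is $-[g,\chi h_1]$. So by (1), the bracket equals
\[
-2\lambda^{-1}[R,Dh_1][R,g]\,n^{-1/2}+O(n^{-3/2}).
\]
By \eqref{Dh} and \eqref{def-R}, $[R,Dh_1]\ne0$. This proves (2) with $c_0\ne0$, and taking $g,F\ge0$ shows that $c_0>0$.

{\bf Step 4.} We prove (3). By compactness, it suffices to work near one density, keeping the $\eps$ and the $h$ chosen for that density. When $Y\equiv1$, the operators $\cP_s$ (for $|s-1|<\eps$), $\cQ$ and $D$ are integrals against $\rho_W(w)\dd w$ of fixed operators. By \eqref{mult}, these have norm at most $C\langle w\rangle^{3\eps}$. So all three depend continuously on $\rho_W$ in norm. Hence $\lambda_s$, $\Pi_s$, $\cT(s)^{-1}$ and $\cG(s)$ are jointly continuous, and they are holomorphic in a fixed disc around $s=1$. Also $\lambda_1''$ stays bounded below. Likewise, the resolvent of $\cQ$ remains bounded near each closed arc of $\{|\zeta|=\lambda\}\setminus\{\lambda\}$. So $r_0$ and all the bounds in Step 2 are locally uniform. The continuity of $R$ follows from \eqref{def-R}.
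\end{proof}

\section{Proof of Theorem \ref{thm-decay}}\label{sec-decay}

We return to the Anderson model. Let $E\in\cL$, let $(W,Y)$ be given by \eqref{def-W}, and let $\cP$ and $\cQ$ be the corresponding operators. For $a\ge1$, define
\[
F_a(\xi):=|\xi_2|^{a-2}\,\E\big[e^{-Y_0\xi_2^2}\rho(E-\Sigma_0-\xi_1/\xi_2)\big],\qquad
F(\xi):=|\xi_2|^{-1}\rho_0(\xi_1/\xi_2).
\]
The function $F$ is homogeneous of degree $-1$, and $\|F\|_\cB=\|\rho_0\|_2\le\|\rho\|_2$. The next lemma is the analogue of the representation in \cite[Lemma 4.2]{RSZ}.

\begin{lemma}\label{lem-FK}
For $n\ge1$ we have $m_n^{1,1}(E)=(F,\cP_1^{n-1}F)$. If $q:=a+b-2>0$, then
\[
m_n^{a,b}(E)=\Gamma(q/2)^{-1}\,[F_b,\cQ^{n-1}F_a].
\]
\end{lemma}

\begin{proof}
For $0\le j\le n$, put $u_j=\phi(x_{n-j})/\phi(x_n)$ and
\[
\Sigma_j=\sum_yG_y,\qquad Y_j=1+\sum_yZ_y,\qquad W_j=E-V_{x_{n-j}}-\Sigma_j,
\]
where $y$ runs over the neighbours of $x_{n-j}$ outside $\{x_0,\dots,x_n\}$. These triples are independent. There are $K$ such neighbours for $j=0$ and $j=n$, and $K-1$ otherwise. So $(W_j,Y_j)$ is a copy of $(W,Y)$ for $0<j<n$. The eigenvalue equation gives
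\[
u_0=1,\qquad u_1=W_0,\qquad(u_j,u_{j+1})=A(W_j)(u_{j-1},u_j),\quad0<j<n .
\]
Also $\phi(x_n)=1/u_n$, $G_{x_1}=u_{n-1}/u_n$ and $\|\phi\|^2=u_n^{-2}\sum_{j=0}^nY_ju_j^2$. Hence \eqref{def-m} becomes
\begin{equation}\label{path}
m_n^{a,b}(E)=\E\Big[\rho\Big(E-\Sigma_n-\frac{u_{n-1}}{u_n}\Big)|u_n|^{a-2}\Big(\sum_{j=0}^nY_ju_j^2\Big)^{-q/2}\Big].
\end{equation}
For $a=b=1$ this equals $\E F(u_{n-1},u_n)=\int F(w,1)\,\cP^{n-1}F(1,w)\dd w$. The integrand is the value at $(1,w)$ of a function that is homogeneous of degree $-2$. So the integral is $(F,\cP_1^{n-1}F)$.

For nonnegative Borel functions $p$ and $f$, we claim that
\begin{equation}\label{general-FK}
\int_\R\E\Big[p(t,Y_0)\,e^{-t^2\sum_{j=1}^{n-1}Y_ju_j^2}f(tu_{n-1},tu_n)\Big]\frac{\mathrm dt}{|t|}=[g,\cQ^{n-1}f],
\end{equation}
where $g(\xi)=\xi_2^{-2}\,\E[p(\xi_2,Y_0)\rho(E-\Sigma_0-\xi_1/\xi_2)]$. Indeed, by the Markov property the expectation on the left is $\E[p(t,Y_0)\cQ^{n-1}f(t,tW_0)]$. Given $(\Sigma_0,Y_0)$, the variable $tW_0$ has density $|t|^{-1}\rho(E-\Sigma_0-\cdot/t)$. This proves \eqref{general-FK}.

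Now let $q>0$. Insert
\[
T^{-q/2}=\Gamma(q/2)^{-1}\int_\R|t|^{q-1}e^{-Tt^2}\dd t
\]
into \eqref{path}, and integrate out $(\Sigma_n,Y_n)$. Up to the factor $\Gamma(q/2)^{-1}$, we obtain the left side of \eqref{general-FK} with $p(t,y)=|t|^be^{-yt^2}$ and $f=F_a$. For this $p$ we have $g=F_b$.
\end{proof}

To apply Theorem \ref{thm-conditioned} we need a moment of $Y$. The branching of the tree turns almost sure finiteness into such a moment.

\begin{lemma}\label{lem-moment}
For every $E\in\cL$ there is $\kappa_0>0$ with $\E Y^{\kappa_0}<\infty$.
\end{lemma}

\begin{proof}
If $K=1$, then $Y=1$. Let $K\ge2$, and put $\tilde Z_y=Z_y/(1+G_y^2)$. For a child $y'$ of $y$, let $W'=E-V_y-\sum_{y''}G_{y''}$, where the sum is over the other children of $y$. Then $W'$ is a copy of $W$ that is independent of $\tilde Z_{y'}$. By \eqref{recursion}, $(G_y,G_yG_{y'})=A(W')(1,G_y)$, and
\[
Z_y\ge G_y^2Z_{y'}=\tilde Z_{y'}\,|(G_y,G_yG_{y'})|^2 .
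\]
Hence $\tilde Z_y\ge\|A(W')\|^{-2}\tilde Z_{y'}$.

Choose $T>1$ with $\P(\|A\|^2\le T)\ge9/10$, and let $p(t)=\P(\tilde Z_y>t)$. Then $p(t)\to0$ as $t\to\infty$. The variables $\tilde Z_{y'}$ are independent, so Bonferroni's inequality gives
\[
p(t)\ge\tfrac9{10}Kp(Tt)-K^2p(Tt)^2\ge\tfrac32p(Tt)
\]
for all large $t$. Thus $\tilde Z_y$ has a positive moment. By \eqref{G-tail} and the Cauchy--Schwarz inequality, so does $Z_y$.
\end{proof}

We will use the following bound. Write $\xi=(zt,t)$, so that $\mathrm d\xi=|t|\dd t\dd z$ and $\omega(\xi)\le\langle z\rangle\max(|t|,|t|^{-1})$. Then
\begin{equation}\label{norm-test}
|f(zt,t)|\le|t|^{-1}\min(|t|,|t|^{-1})^{2\eps}k(z)\quad\Longrightarrow\quad\|f\|_\eps^2\le\frac2\eps\int\langle z\rangle^{2\eps}k(z)^2\dd z .
\end{equation}
For $k=\rho_0$ the last integral is at most $\|\rho\|_\infty\E\langle W_0\rangle^{2\eps}$, which is finite if $2\eps\le\kappa$.

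\begin{proof}[Proof of Theorem \ref{thm-decay}, except part (2)]
By Lemmas \ref{lem-elliptic} and \ref{lem-moment}, {\bf (H2)} holds. Lemma \ref{lem-transfer} gives $0<\lambda(E)<1$. Together with Lemma \ref{lem-FK}, it also gives (3), with $C''=(h,F)^2/(\lambda\,(h,h))$.

If $a>1$, then $0\le F_a(zt,t)\le|t|^{a-2}e^{-t^2}\rho_0(z)$. By \eqref{norm-test}, $F_a\in\cX_\eps$ for small $\eps$. So Lemma \ref{lem-FK} and Theorem \ref{thm-conditioned}(1) give (1), with
\begin{equation}\label{def-Ca}
C_a(E)=\lambda^{-1/2}[R,F_a]\in(0,\infty).
\end{equation}
Since $\sum_x\phi(x)^2=\|\phi\|^2$, formula \eqref{def-m} yields
\begin{equation}\label{sum-rule}
\sum_{n\ge1}(K+1)K^{n-1}m_n^{2,2}(E)\le\nu(E)\le\|\rho\|_\infty .
\end{equation}
In view of (1), this forces $K\lambda(E)\le1$.
\end{proof}

This proof used $\nu(E)>0$ only through $\P(|W|<2)>0$. Conversely, that condition implies $\nu(E)>0$, by (1) and \eqref{sum-rule}. Therefore
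\[
\cL_+=\{E\in\cL:\P(|W|<2)>0\}.
\]
For $K=1$ this set is $\supp\rho+(-2,2)$.

The next lemma is the main step towards Theorem \ref{thm-jump}. Its bound does not deteriorate as $K\lambda(E)$ approaches $1$.

\begin{lemma}\label{lem-uniform}
Let $\mathcal E\subset\cL$ be bounded, and suppose that $\inf_{E\in\mathcal E}\P(|W|<2)>0$. Then
\[
\sup_{E\in\mathcal E}\P(Z_y(E)>t)\le Ct^{-1/8},\qquad t\ge1 .
\]
\end{lemma}

\begin{proof}
The densities $\rho_W$, $E\in\mathcal E$, are mixtures of translates of $\rho(-\,\cdot)$, and their $\kappa$-th moments are bounded. By the Kolmogorov--Riesz theorem, they form a relatively compact subset of $L^1(\langle w\rangle^{\kappa/2}\mathrm dw)$. Every density in its closure is bounded and charges $(-2,2)$. Let $\cQ_0$ be the operator $\cQ$ with $Y$ replaced by $1$, and let $\eps=\kappa/4$. Since $K\lambda(E)\le1$, Theorem \ref{thm-conditioned}(1),(3) give
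\begin{equation}\label{green}
\sum_{n\ge0}K^n\big|[g,\cQ_0^nf]\big|\le C\|f\|_\eps\|g\|_\eps\qquad\text{uniformly in }E\in\mathcal E .
\end{equation}

Take $y=x_1$, so that $Z_y=\sum_{x\in\T_y}\phi(x)^2$. For $x\in\T_y$, let $S_x$ be the sum of $\phi^2$ over the strict ancestors of $x$ in $\T_y$. We claim that, for all $\tau\in\R$,
\begin{equation}\label{truncation}
1_{\{\tau^2Z_y>1\}}\le\sum_{x\in\T_y}\min(\tau^2\phi(x)^2,1)\,e^{1-\tau^2S_x}.
\end{equation}
Suppose that $\tau^2Z_y>1$, and let $\mathcal A=\{x\in\T_y:\tau^2S_x\le1\}$. If $\mathcal A=\T_y$, then $\sum_{x\in\mathcal A}\tau^2\phi(x)^2>1$. Otherwise, choose a vertex outside $\mathcal A$ of minimal depth. Its strict ancestors lie in $\mathcal A$, and they already contribute more than $1$ to this sum. In both cases \eqref{truncation} follows.

Let $T\ge1$. Multiply \eqref{truncation} by $|\tau|^{-3/2}1_{\{|G_y|\le T\}}$, integrate over $|\tau|\le1$, and take expectations. The left side becomes $4\,\E[(Z_y^{1/4}-1)_+;|G_y|\le T]$. On the right side, each of the $K^{n-1}$ vertices at distance $n$ from $o$ contributes as much as $x_n$. In the notation of Lemma \ref{lem-FK}, substitute $\tau=tu_n$. Then $\tau\phi(x_n)=t$ and $\tau^2S_{x_n}=t^2\sum_{j=1}^{n-1}u_j^2$. By \eqref{general-FK} with $Y_1,\dots,Y_{n-1}$ replaced by $1$, the contribution of $x_n$ is $e\,[g,\cQ_0^{n-1}f]$, where
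\[
g(zt,t)=\min(1,t^{-2})\rho_0(z),\qquad f(zt,t)=|t|^{-1/2}1_{\{|t|\le1,\,|z|\le T\}} .
\]
By \eqref{norm-test}, $\|g\|_\eps\le C$ and $\|f\|_\eps\le CT$. So \eqref{green} gives $\E[Z_y^{1/4};|G_y|\le T]\le CT$. With Markov's inequality and \eqref{G-tail}, we conclude that $\P(Z_y>T^8)\le C/T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-decay}(2)]
By Lemma \ref{lem-uniform} with $\mathcal E=\{E\}$, the variable $Y_0$ has a positive moment. For $\xi=(zt,t)$ and $\eps\le1$,
\[
|e^{-Y_0t^2}-\chi(\xi)|\le(Y_0^\eps+\langle z\rangle^{2\eps})\min(|t|,|t|^{-1})^{2\eps}.
\]
So \eqref{norm-test} applies to $F_1-\chi F$ with $k(z)=\E[(Y_0^\eps+\langle z\rangle^{2\eps})\rho(E-\Sigma_0-z)]$. By Jensen's inequality,
\[
\int\langle z\rangle^{2\eps}k(z)^2\dd z\le\|\rho\|_\infty\,\E\big[\langle W_0\rangle^{2\eps}(Y_0^\eps+\langle W_0\rangle^{2\eps})^2\big],
\]
which is finite for small $\eps$. Hence $F_1-\chi F\in\cX_\eps$. By Theorem \ref{thm-conditioned}(1),(2),
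\[
[F_a,\cQ^nF_1]=n^{-1/2}\lambda^n\big(c_0\,(h,F)\,[R,F_a]+O(n^{-1})\big).
\]
The result follows from Lemma \ref{lem-FK} and the symmetry of $\cQ$.
\end{proof}

\section{Proof of Theorem \ref{thm-jump} and Theorem \ref{thm-line}}\label{sec-rest}

\begin{proof}[Proof of Theorem \ref{thm-jump}]
By Lemma \ref{lem-elliptic}, we may take $\mathcal E=\cL_\eta$ in Lemma \ref{lem-uniform}. So there is $T$ such that $\|\rho\|_\infty\P(\|\phi\|^2>T)\le\eta/2$ on $\cL_\eta$. By \eqref{def-m},
\[
m_0^{2,2}(E)\ge T^{-1}\big(\nu(E)-\eta/2\big)\ge\nu(E)/(2T).
\]
Thus $\mathcal I\ge1/(2T)$ on $\cL_\eta$.

Now let $E^{(j)}\in\cL_\eta$ converge to $E$. The function $Z_y(\cdot)$ is lower semicontinuous. By Fatou's lemma and Lemma \ref{lem-uniform},
\[
\E Z_y(E)^{1/10}\le\liminf_{j\to\infty}\E Z_y(E^{(j)})^{1/10}<\infty .
\]
Hence $E\in\cL$. By the Cauchy--Schwarz inequality,
\[
|G_y(E^{(j)})-G_y(E)|\le|E^{(j)}-E|\,\big(Z_y(E^{(j)})Z_y(E)\big)^{1/2},
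\]
and the right side tends to $0$ in probability. So the densities $\rho_0$ at the energies $E^{(j)}$ converge in $L^1$ to the one at $E$. They are uniformly bounded, so \eqref{G-tail} gives $\nu(E^{(j)})\to\nu(E)$. Therefore $E\in\cL_\eta$, and $\cL_\eta$ is compact.

Finally, suppose that $\rho$ is bounded away from zero on compact sets. By the tail bound in \eqref{G-tail}, $\nu(E)=\E\rho(E-\sum_{y\sim o}G_y)$ is bounded below on bounded subsets of $\cL$. Each such subset is therefore contained in some $\cL_\eta$, and the remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-line}]
Here $Y\equiv1$, and $E\mapsto\rho_W=\rho(E-\cdot)$ is continuous in $L^1(\langle w\rangle^\kappa\mathrm dw)$.

(1) Let $\eps=\kappa/4$. By \eqref{norm-test}, $\|F_2\|_\eps$ is bounded on $I$. By Theorem \ref{thm-conditioned}(3), $C_2$ is bounded on $I$ and
\[
m_n^{2,2}(E)=n^{-3/2}\lambda(E)^n\big(C_2(E)^2+O(n^{-1})\big)\quad\text{uniformly on }I .
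\]
It remains to bound $C_2$ from below. By Lemma \ref{lem-uniform}, there is $T$ with $\P(Y_0\le T,|W_0|\le T)\ge1/2$ on $I$. Hence $F_2(zt,t)\ge e^{-Tt^2}k(z)$ for some function $k$ in the set
\[
\Big\{k:\ 0\le k\le\|\rho\|_\infty1_{[-T,T]},\ \int k\ge1/2\Big\}.
\]
This set is weakly compact in $L^2(\R)$. The functions $R$, for $E\in I$, are a.e.\ positive and form a compact subset of $\cX_{-\eps}$. The pairing of $R$ with $e^{-Tt^2}k(z)$ is positive and jointly continuous on the product of these two sets. So it is bounded below, and by \eqref{def-Ca} so is $C_2$.

(2) Since $\cL=\R$, the spectrum is almost surely pure point \cite{SW}. Together with \eqref{wiener}, this gives
\[
M_n^{2,2}(I)\le\E\sup_t\big|\langle\delta_n,e^{-itH}1_I(H)\delta_0\rangle\big|\le M_n^{1,1}(I).
\]
The compact operator $\cP_1^2$ is norm continuous in $E$, so $\lambda(E)$ is continuous on $\R$. The open set $I\cap\cL_+$ is dense in $I\cap S$. So for $0<\lambda'<e^{-\gamma_I}$, the set $\{E\in I\cap\cL_+:\lambda(E)>\lambda'\}$ has positive measure. By Theorem \ref{thm-decay} and Fatou's lemma, $M_n^{2,2}(I)/(\lambda')^n\to\infty$.

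For the upper bound, Lemma \ref{lem-FK} gives
\[
M_n^{1,1}(I)\le\|\rho\|_2^2\int_{I\cap S}\|\cP_1^{n-1}\|\dd E .
\]
In the product $\cC U_1\cC U_1\cC$ from \eqref{CU}, insert $1_{\{|w|\le T\}}$ on both sides of the middle factor. As in Lemma \ref{lem-transfer}(1), this changes the operator by at most $CT^{-1/2}$ in norm. By Young's inequality,
\[
\|\cP_1^3\|\le CT^{-1/2}+\P(|E-V|\le2T).
\]
Taking $T=|E|/4$ gives $\|\cP_1^3\|\le C|E|^{-\kappa/2}$ for $|E|\ge1$. So for large $T'$, the energies $|E|>T'$ contribute $O(e^{-n\gamma_I})$ to the integral.

Let $\lambda'>e^{-\gamma_I}$. Each point of the closure of $I\cap S$ has a neighbourhood on which $\|\cP_1^m\|\le(\lambda')^m$ for some $m$. By compactness, the energies $|E|\le T'$ contribute $O((\lambda')^n)$. This proves that both limits equal $-\gamma_I$. Since $\lambda$ is continuous, is smaller than $1$ and vanishes at infinity, $\gamma_I>0$.

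It remains to compare $\gamma_I$ with $\Lambda$. Fix $E\in\R$, and let $B_n$ be a product of $n$ independent copies of $A$. From $\cP_1^n1\ge\E\|B_n\|^{-1}$ we get $\lambda(E)^n\ge\E\|B_n\|^{-1}$. By the proof of Lemma \ref{lem-rigid}, the support of $A$ generates the group $SL_2(\R)$. So the semigroup it generates is unbounded and strongly irreducible. Also $\E(\log\|A\|)^2<\infty$. Under these conditions, $(\log\|B_n\|-n\Lambda(E))/\sqrt n$ converges in law to a centred normal variable with positive variance \cite[Theorem 1.1]{BQ}. Hence, for large $n$,
\[
\lambda(E)^n\ge e^{-n\Lambda(E)+\sqrt n}\;\P\big(\log\|B_n\|\le n\Lambda(E)-\sqrt n\big)>e^{-n\Lambda(E)} .
\]
Thus $\Lambda>-\log\lambda$ on $\R$. In particular, $\Lambda$ tends to infinity with $|E|$. It is also continuous \cite{FK}, so it attains its infimum on the closure of $I\cap S$. Evaluating at a minimizer gives $\gamma_I<\inf_{I\cap S}\Lambda$.
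\end{proof}

\begin{thebibliography}{99}

\bibitem{AAT} R. Abou-Chacra, P. W. Anderson and D. J. Thouless: A selfconsistent theory of localization. \emph{J. Phys. C} {\bf 6} (1973).

\bibitem{AL} A. Aggarwal and P. Lopatto: Mobility edge for the Anderson model on the Bethe lattice. Preprint (2025).

\bibitem{AM} M. Aizenman and S. Molchanov: Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} {\bf 157} (1993).

\bibitem{AW} M. Aizenman and S. Warzel: Resonant delocalization for random Schr\"odinger operators on tree graphs. \emph{J. Eur. Math. Soc.} {\bf 15} (2013).

\bibitem{AWbook} M. Aizenman and S. Warzel: \emph{Random Operators: Disorder Effects on Quantum Spectra and Dynamics}. American Mathematical Society, 2015.

\bibitem{AS} M. Avery and A. Scheel: Asymptotic stability of critical pulled fronts via resolvent expansions near the essential spectrum. \emph{SIAM J. Math. Anal.} {\bf 53} (2021).

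\bibitem{Bap} V. Bapst: The large connectivity limit of the Anderson model on tree graphs. \emph{J. Math. Phys.} {\bf 55} (2014).

\bibitem{BQ} Y. Benoist and J.-F. Quint: Central limit theorem for linear groups. \emph{Ann. Probab.} {\bf 44} (2016).

\bibitem{DF} P. G. Dodds and D. H. Fremlin: Compact operators in Banach lattices. \emph{Israel J. Math.} {\bf 34} (1979).

\bibitem{Fur} H. Furstenberg: Noncommuting random products. \emph{Trans. Amer. Math. Soc.} {\bf 108} (1963).

\bibitem{FK} H. Furstenberg and Y. Kifer: Random matrix products and measures on projective spaces. \emph{Israel J. Math.} {\bf 46} (1983).

\bibitem{GZ} L. Ge and X. Zhao: Exponential dynamical localization in expectation for the one dimensional Anderson model. \emph{J. Spectr. Theory} {\bf 10} (2020).

\bibitem{Gog} A. A. Gogolin: Electron density distribution for localized states in a one-dimensional disordered system. \emph{Sov. Phys. JETP} {\bf 44} (1976).

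\bibitem{GMR} A. A. Gogolin, V. I. Mel'nikov and E. I. Rashba: Conductivity in a disordered one-dimensional system induced by electron-phonon interaction. \emph{Sov. Phys. JETP} {\bf 42} (1975).

\bibitem{GLP} I. Grama, \'E. Le Page and M. Peign\'e: Conditioned limit theorems for products of random matrices. \emph{Probab. Theory Related Fields} {\bf 168} (2017).

\bibitem{JL} V. Jak\v si\'c and Y. Last: Simplicity of singular spectrum in Anderson-type Hamiltonians. \emph{Duke Math. J.} {\bf 133} (2006).

\bibitem{JKL} S. Jitomirskaya, H. Kr\"uger and W. Liu: Exact dynamical decay rate for the almost Mathieu operator. \emph{Math. Res. Lett.} {\bf 27} (2020).

\bibitem{Kato} T. Kato: \emph{Perturbation Theory for Linear Operators}, second edition. Springer, 1976.

\bibitem{KS} H. Kunz and B. Souillard: Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires. \emph{Comm. Math. Phys.} {\bf 78} (1980).

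\bibitem{MF} A. D. Mirlin and Y. V. Fyodorov: Localization transition in the Anderson model on the Bethe lattice: spontaneous symmetry breaking and correlation functions. \emph{Nuclear Phys. B} {\bf 366} (1991).

\bibitem{RSZ} Y.-X. Ren, R. Song and Y. Zhu: Asymptotic behaviors of subcritical branching killed L\'evy processes. arXiv:2503.03580.

\bibitem{RV} B. Rifkind and B. Vir\'ag: Eigenvectors of the 1-dimensional critical random Schr\"odinger operator. \emph{Geom. Funct. Anal.} {\bf 28} (2018).

\bibitem{RT} T. Rizzo and M. Tarzia: Localized phase of the Anderson model on the Bethe lattice. \emph{Phys. Rev. B} {\bf 110} (2024).

\bibitem{SW} B. Simon and T. Wolff: Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.} {\bf 39} (1986).

\bibitem{TM} K. S. Tikhonov and A. D. Mirlin: From Anderson localization on random regular graphs to many-body localization. \emph{Ann. Physics} {\bf 435} (2021).

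\bibitem{Zir} M. R. Zirnbauer: Localization transition on the Bethe lattice. \emph{Phys. Rev. B} {\bf 34} (1986).

\end{thebibliography}
\end{document}
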